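\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}[section]

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Imm}{\mathbb{I}_n}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Non-uniqueness for inverse conductivity from power densities\\ in dimension $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
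Monard and Bal asked whether a bounded, uniformly elliptic conductivity $\gamma$ is determined by the power densities $\nabla u\cdot\gamma\nabla u$ of all solutions of $\nabla\cdot(\gamma\nabla u)=0$, and gave a reconstruction for tensors of class $C^{1,\alpha}$. We show that the answer is negative in every dimension $n\ge3$, even for scalar conductivities. We construct a scalar conductivity on a shell, bounded above and below, which forces every solution to be constant in the cube enclosed by the shell. The conductivity in that cube then has no influence on any potential, current or power density. In the other direction, we prove that a tensor with the unique continuation property, for instance a Lipschitz tensor, is determined by its power densities among all bounded, uniformly elliptic tensors.
\end{abstract}

\section{Introduction}

Coupling electrical measurements with ultrasound gives access to the electrical power dissipated at each point of a body \cite{Ammari}. Let $X\subset\Rm^n$ be a bounded, connected Lipschitz domain. Denote by $\Sigma(X)$ the set of measurable symmetric matrix fields $\gamma$ such that $\kappa^{-1}\Imm\le\gamma\le\kappa\Imm$ almost everywhere, for some $\kappa\ge1$. For $g\in H^{1/2}(\partial X)$, let $u_g\in H^1(X)$ solve
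\begin{equation}\label{eq:cond}
\nabla\cdot(\gamma\nabla u)=0\quad(X),\qquad u|_{\partial X}=g,
\end{equation}
and define its \emph{power density} $\cH_\gamma[g]:=\nabla u_g\cdot\gamma\nabla u_g\in L^1(X)$. We study the uniqueness question in \cite[Problem 1.1]{MB}.

\begin{problem}[Monard and Bal]\label{prob}
Let $\gamma,\gamma'\in\Sigma(X)$ satisfy $\cH_\gamma[g]=\cH_{\gamma'}[g]$ for every $g$. Must $\gamma=\gamma'$?
\end{problem}

For regular coefficients, much more than uniqueness is known. Scalar conductivities were reconstructed in \cite{CFGK} in two dimensions and in \cite{BBMT} in three, and planar tensors were reconstructed in \cite{MB2}. For $n\ge3$, Monard and Bal \cite{MB} derived explicit, stable reconstruction formulas under rank conditions on finitely many solutions. They used the Runge approximation to show that these conditions can be met locally whenever $\gamma\in C^{1,\alpha}(\overline X)$. The linearized problem was analyzed in \cite{BGM}, and three-dimensional algorithms were developed in \cite{MR}.

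The integral of $\cH_\gamma[g]$ is the quadratic form of the Dirichlet-to-Neumann map, so Problem \ref{prob} has more data than Calder\'on's problem. For the latter, scalar conductivities in $\Sigma(X)\cap W^{1,2}(X)$ are determined within that class \cite[Theorem 1.4]{CJLT1}. On the other hand, a preprint of OpenAI \cite{OpenAI} gives two bounded, uniformly positive scalar conductivities in dimension three with the same Dirichlet-to-Neumann map. Chen, Jiang, Liu and Tao \cite{CJLT1,CJLT2} extended this to all $n\ge3$ and to $W^{1,p}$ with $p<2$. In these examples, every solution $u$ takes a constant value $c$ on a Cantor set of measure zero. The second conductivity has the form $\rho^2\gamma$, and its solutions are $c+(u-c)/\rho$. The interior fields thus differ, and the equality obtained concerns boundary data only. Earlier examples, with partial boundary data \cite{DKN}, rest on the failure of unique continuation below Lipschitz regularity \cite{Plis,Miller}. An open set can also be hidden by a singular change of variables \cite{GLU}, but the resulting tensor is degenerate and does not belong to $\Sigma(X)$.

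The present work shows that an open set can be shielded exactly by a uniformly elliptic scalar conductivity. This answers Problem \ref{prob} in the negative for all $n\ge3$. We also show that non-uniqueness can only occur when unique continuation fails.

\section{Statement of the main results}\label{sec:statement}

Throughout, $n\ge3$, cubes are closed with sides parallel to the axes, and
\[
Q:=[-1,1]^n,\qquad \Omega:=\{x\in\Rm^n:\ 1<|x|_\infty<2\}.
\]

\subsection{Non-uniqueness}

\begin{theorem}[A uniformly elliptic shield]\label{thm:shield}
There exist $\kappa\ge1$ and a measurable function $\sigma:\Rm^n\to[\kappa^{-1},\kappa]$, equal to $1$ outside $\Omega$, with the following property. Let $X$ be an open set containing $2Q$, and let $\gamma\in\Sigma(X)$ coincide with $\sigma\Imm$ on $\Omega$. Then every $u\in H^1_{\rm loc}(X)$ solving $\nabla\cdot(\gamma\nabla u)=0$ in $X$ is constant on $Q$.

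The function $\sigma$ is smooth outside a compact set of measure zero. Given $\theta\in(0,1)$, one can choose $\kappa$ and $\sigma$ so that $\sigma-1\in W^{s,p}(\Rm^n)$ whenever $s>0$, $p\ge1$ and $sp<\theta$.
\end{theorem}

\begin{corollary}[Negative answer to Problem \ref{prob}]\label{cor:non}
For every $X$ as in the introduction, there exist a scalar $\gamma\in\Sigma(X)$, equal to $1$ near $\partial X$, and a cube $Q_0\subset X$ with the following property. Every $\gamma'\in\Sigma(X)$ which agrees with $\gamma$ outside $Q_0$ satisfies
\[
u'_g=u_g,\qquad \gamma'\nabla u'_g=\gamma\nabla u_g,\qquad \cH_{\gamma'}[g]=\cH_\gamma[g]\qquad\text{for all } g\in H^{1/2}(\partial X),
\]
where $u'_g$ denotes the solution for $\gamma'$.
\end{corollary}

\begin{proof}
Translate and dilate $\sigma$ so that the image of $2Q$ lies in $X$, and let $Q_0$ be the image of $Q$. Since $\nabla u_g=0$ on $Q_0$, we have $\gamma'\nabla u_g=\gamma\nabla u_g$ in $X$. Hence $u'_g=u_g$.
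\end{proof}

\begin{remark}
Corollary \ref{cor:non} applies to any measurement computed from the potentials and the currents, in the interior or at the boundary. Also, by placing dilated copies of $\sigma$ on the shells $2^j\Omega$, $j\ge0$, one obtains a uniformly elliptic scalar equation on $\Rm^n$ whose only entire solutions, whatever their growth, are the constants.
\end{remark}

\paragraph{Method:}
The proof has a local part and a global part. Locally, we show that finitely many Cauchy data on a cube can be produced \emph{exactly} by a scalar conductivity, provided that they are produced by a nonlocal operator with a positive kernel (Theorem \ref{thm:exact}). Globally, we use this to make the Whitney cubes of $\Omega$ reproduce an infinite resistor network. The network accepts arbitrary voltages on $\partial Q$, yet the corresponding solutions are constant, with no flux, on $\partial(2Q)$.

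Several ingredients have precedents. The approximation of nonlocal energies by conductivities is due to Camar-Eddine and Seppecher \cite{CES}, and that of tensors by scalars to Marino and Spagnolo \cite{MS}. Prescribing Cauchy data exactly on a building block, and testing a global solution against solutions which extend by constants, is the strategy of \cite{OpenAI}. There, a block carries two solutions and the blocks accumulate on a Cantor set. To make them accumulate on a closed surface, we need blocks which meet along edges and carry many solutions. Theorem \ref{thm:exact} provides these, by a different construction.

\subsection{Uniqueness}

We say that $\gamma\in\Sigma(X)$ has the \emph{unique continuation property} if the following holds for every closed ball $B\subset X$. Whenever $v\in H^1_0(X)$ satisfies $\int_X\gamma\nabla v\cdot\nabla\varphi=0$ for all $\varphi\in H^1(X)$ vanishing on $B$, we have $v=0$ on $X\setminus B$. Tensors that are Lipschitz on $\overline X$ have this property: extend $\gamma$ to a large ball, extend $v$ by zero, and apply unique continuation from open sets \cite{GL}.

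\begin{theorem}[Uniqueness under unique continuation]\label{thm:unique}
Let $X$ be as in the introduction, and let $\gamma\in\Sigma(X)$ have the unique continuation property. If $\gamma'\in\Sigma(X)$ and $\cH_{\gamma'}=\cH_\gamma$, then $\gamma'=\gamma$ almost everywhere.
\end{theorem}

\begin{remark}
As far as uniqueness is concerned, this replaces the $C^{1,\alpha}$ hypothesis of \cite{MB} by unique continuation alone. It does not come with a stability estimate. We leave open whether Problem \ref{prob} has a positive answer for all continuous, or all H\"older continuous, tensors. Our shield is discontinuous, and we do not estimate its contrast $\kappa$.
\end{remark}

\paragraph{Outline:}
Section \ref{sec:local} contains the construction on a single cube. In Section \ref{sec:global} we build the network and prove Theorems \ref{thm:shield} and \ref{thm:unique}. Two elementary lemmas are collected in the appendix.

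\section{Local constructions}\label{sec:local}

\subsection{Admissible Cauchy data}

\paragraph{Setting and preliminaries:}
Fix an integer $N$. A \emph{tuple} on a cube $q$ is a family $W=(w_1,\dots,w_m)$ of smooth functions on $q$, with $m\le N$. We always set $w_0:=1$. With $\nu$ the outward normal, define
\[
[v,w]_q:=\int_{\partial q}(v\,\partial_\nu w-w\,\partial_\nu v).
\]
This bracket is additive when a cube is tiled by smaller cubes. We call $W$ \emph{reciprocal} on $q$ if $[w_a,w_b]_q=0$ for $0\le a,b\le m$. A scalar conductivity $\sigma$ \emph{realizes} $W$ on $q$ if there is $U\in W+H^1_0(q)^m$ such that
\begin{equation}\label{eq:realize}
\int_q\sigma\nabla U\cdot\nabla\varphi=\int_{\partial q}\varphi\,\partial_\nu W\qquad\text{for all }\varphi\in H^1(q).
\end{equation}

Put $c_*:=1/(4n)$ and
\[
A_*(x):=\Imm-c_*\,x\otimes x-\tfrac12c_*(n+1)\operatorname{diag}(1-x_1^2,\dots,1-x_n^2).
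\]
On $Q$ we have $\frac12\Imm\le A_*\le\Imm$ and $\nabla\cdot A_*=0$, while $A_*\nu=\nu-c_*x$ on $\partial Q$. For $A\in\{\Imm,A_*\}$, let $\Lambda_A$ be the Dirichlet-to-Neumann map of $A$ on $Q$. Lemma \ref{lem:flux} gives
\begin{equation}\label{eq:flux}
\|\Lambda_Af\|_{L^\infty(\partial Q)}\le C\big(\rho^{-1}\|f\|_{L^\infty(Q)}+\rho\|\nabla^2f\|_{L^\infty(Q)}\big),\qquad 0<\rho\le1.
\end{equation}
For a bounded symmetric kernel $k$ on $\partial Q\times\partial Q$, set
\[
K_kf(x):=\int_{\partial Q}k(x,y)\big(f(x)-f(y)\big)\,dy.
\]
The \emph{defect} of $f$ with respect to $(A,k)$ is the function $\partial_\nu f-\Lambda_Af-K_kf$ on $\partial Q$. The matrix $A_*$ was chosen so that
\begin{equation}\label{eq:affine}
\text{affine functions have zero defect with respect to }(A_*,k_*),\qquad k_*:=c_*/|\partial Q|.
\end{equation}

\begin{definition}[Admissibility]\label{def:adm}
A tuple $W$ on $Q$ belongs to $\cC(R,M)$ if:
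\begin{itemize}
\item[(i)] $W$ has zero defect with respect to some $(A,k)$, where $A\in\{\Imm,A_*\}$ and $R^{-1}\le k\le R$;
\item[(ii)] $|W|\le R$ on $\partial Q$, and the Gram matrix of $w_0,\dots,w_m$ in $L^2(\partial Q)$ has all its eigenvalues at least $R^{-1}$;
\item[(iii)] $\|W\|_{C^2(Q)}\le M$.
\end{itemize}
A tuple on a cube $q$ is \emph{$(R,M)$-admissible} if it is obtained from an element of $\cC(R,M)$ by a similarity of $Q$ onto $q$ and an invertible affine map of $\Rm^m$.
\end{definition}

Admissible tuples are reciprocal, since $\Lambda_A+K_k$ is symmetric and annihilates constants. Conversely, Lemma \ref{lem:kernel} shows that small defects can be absorbed into the kernel. If $W$ is reciprocal, satisfies (ii) and has defect $\Phi$ with respect to $(A,k)$, then
\begin{equation}\label{eq:absorb}
W\text{ has zero defect with respect to some }(A,k'),\qquad \|k'-k\|_\infty\le C(n,N,R)\|\Phi\|_\infty.
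\end{equation}

\begin{theorem}[Exact realization]\label{thm:exact}
Given $N,R,M$ and $\theta\in(0,1)$, there is $\kappa$ such that every $W\in\cC(R,M)$ is realized on $Q$ by a scalar conductivity $\sigma$ with $\kappa^{-1}\le\sigma\le\kappa$.

Moreover, up to a null set, $Q$ is tiled by cubes whose sides $\ell_i$ satisfy $\sum_i\ell_i^{n-\theta}\le2^{n+1}$. On each of them, $\sigma$ is a similar copy of a member of a fixed finite family of smooth functions.
\end{theorem}

The idea is to realize $W$ on a slightly smaller cube, and to push the error into a layer of small cubes on which the data are again admissible, with the same constants.

\subsection{Approximate realization}

The next lemma is a version of the density theorem of \cite{CES}, adapted to our geometry. It is the only place in the proof of Theorem \ref{thm:shield} where $n\ge3$ is needed.

\begin{lemma}\label{lem:approx}
Let $D^-$ be a cube in the interior of a cube $D^+$. Let $A\in\Sigma(D^+)$ equal $\Imm$ outside $D^-$, and let $k\ge0$ be a bounded symmetric kernel on $\partial D^-\times\partial D^-$. Set
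\begin{equation}\label{eq:energy}
\cE(v):=\int_{D^+}A\nabla v\cdot\nabla v+\frac12\iint k(x,y)\big(v(x)-v(y)\big)^2\,dx\,dy.
\end{equation}
Given $\varepsilon>0$ and finitely many $f\in C^\infty(D^+)$, there is a smooth positive scalar $\sigma$, equal to $1$ outside $D^-$, with the following property. For each of these $f$, the solution of $\nabla\cdot(\sigma\nabla u)=0$ in $f+H^1_0(D^+)$ is within $\varepsilon$ in $L^2(D^+)$ of the minimizer of $\cE$ on $f+H^1_0(D^+)$.
\end{lemma}

\begin{proof}
Each choice below can be made simultaneously for finitely many $f$.

\emph{Electrodes.} Tile $D^-$ by cubes of side $h$, and let $C_i$ be those which meet $\partial D^-$. Let $F_i:=C_i\cap\partial D^-$, and let $B_i$ be the cube concentric with $C_i$ of side $h/2$. Let $V_h$ consist of the $v\in H^1(D^+)$ which equal a constant $v_i$ on each $B_i$. The scaled trace and Poincar\'e inequalities give $\|v-v_i\|^2_{L^2(F_i)}\le Ch\|\nabla v\|^2_{L^2(C_i)}$. With $c_{ij}:=\int_{F_i}\int_{F_j}k$, it follows that, uniformly on $V_h$,
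\[
\cE_h(v):=\int_{D^+}A\nabla v\cdot\nabla v+\sum_{i<j}c_{ij}(v_i-v_j)^2=\big(1+O(\sqrt h)\big)\cE(v).
\]

\emph{Wires.} For each $i<j$, join a face of $B_i$ to a face of $B_j$ by a smooth arc in the interior of $D^-$. Take it straight and normal to the faces near its ends, and otherwise disjoint from all the $B_l$. As $n\ge3$, the arcs can be taken pairwise disjoint. Thicken them to disjoint tubes, parametrized by diffeomorphisms $\Psi_{ij}(s,y)$ with $s\in[0,1]$, $y\in\Rm^{n-1}$, $|y|\le t_0$, whose end discs lie in those faces. For $t<t_0$, define $\cE_{h,t}$ by replacing $(v_i-v_j)^2$ in $\cE_h$ with the mean over $|y|<t$ of
\[
\int_0^1|\partial_s(v\circ\Psi_{ij})(s,y)|^2\,ds.
\]
By the Cauchy--Schwarz inequality, $\cE_{h,t}\ge\cE_h$ on $V_h$.

\emph{A competitor.} Let $u$ minimize $\cE$ on $f+H^1_0$, and let $v\in f+H^1_0$ be smooth, with energy close to $\cE(u)$. Using a cutoff in $C_i$, replace $v$ on $B_i$ by its value at the center. This gives $v^h\in V_h$, with gradient bounded uniformly in $h$, which differs from $v$ on a set of volume $O(h)$. Hence $v^h\to v$ in $H^1$.

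Since $n-1\ge2$, there are Lipschitz functions $\chi_t(y)$, supported in $|y|<t_0$ and equal to $1$ for $|y|\le t$, with $\|\chi_t\|_{H^1}\to0$ as $t\to0$. In each tube, add $\chi_t(y)\big((1-s)v^h_i+sv^h_j-v^h\big)$ to $v^h$. This term vanishes on the end discs. The result $v^{h,t}$ therefore belongs to $V_h$, and $\cE_{h,t}(v^{h,t})\to\cE_h(v^h)$ as $t\to0$.

Let $u^{h,t}$ minimize $\cE_{h,t}$ on $V_h\cap(f+H^1_0)$. The preceding bounds show that $\cE(u^{h,t}-u)=\cE(u^{h,t})-\cE(u)$ is arbitrarily small if $h$, and then $t$, are small.

\emph{Passing to a scalar.} The form $\cE_{h,t}(v)+L\sum_i\int_{B_i}|\nabla v|^2$ is the energy of a tensor in $\Sigma(D^+)$ equal to $\Imm$ outside $D^-$. As $L\to\infty$, its minimizers on $f+H^1_0$ converge weakly in $H^1$ to $u^{h,t}$. Fix $L$ large. By \cite{MS}, every symmetric uniformly elliptic tensor is the $G$-limit of a sequence of scalar coefficients with uniform positive bounds. Since $G$-convergence is local \cite{JKO}, we may take these equal to $1$ outside $D^-$. The solutions of the Dirichlet problems then converge in $L^2$. Finally, approximate the chosen scalar almost everywhere by smooth functions equal to $1$ outside $D^-$, with uniform positive bounds. The solutions converge in $H^1$.
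\end{proof}

\subsection{Carriers}

On a small cube, a smooth tuple is nearly affine, so its components are nearly dependent. We restore their independence by adding the following functions, which we call \emph{carriers}. Write $x=(x',x_n)$, and call $Q\cap\{x_n=1\}$ the top face.

\begin{lemma}\label{lem:carriers}
There is $c_0=c_0(n,N)>0$ such that, for every $\varepsilon_0>0$, one can find smooth functions $Z_1,\dots,Z_N$, compactly supported in $\{|x'|<\frac12,\ |x_n-1|<\frac12\}$, with the following properties for all affine $l$ and all $s\in\Rm^N$:
\begin{itemize}
\item[(a)] $[Z_a,Z_b]_Q=[Z_a,l]_Q=0$;
\item[(b)] $|Z_a|\le1$ on $\partial Q$, and $\|s\cdot Z+l\|_{L^2(\partial Q)}\ge c_0(|s|+\|l\|_{C^1(Q)})$;
\item[(c)] the defect of $Z_a$ with respect to $(A_*,k_*)$ is at most $\varepsilon_0$ in absolute value.
\end{itemize}
\end{lemma}

\begin{proof}
Fix disjoint closed balls $B_a\subset\Rm^n$ in the indicated region, with centers $p_a$ on the top face. Let $0\le\phi_a\le1$ be a nonzero radial bump centered at $p_a$. Let $\chi_a$ be a cutoff supported in $B_a$ and equal to $1$ near $\supp\phi_a$. On $\partial Q$, set
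\[
z_a:=\phi_a\sin\big(\lambda(x_1-p_{a,1})\big),\qquad j_a:=\Lambda_{A_*}z_a+K_{k_*}z_a.
\]
As $\int z_a=0$, we have $K_{k_*}z_a=c_*z_a$. We claim that $(1-\chi_a)j_a\to0$ uniformly as $\lambda\to\infty$.

Let $\cL:=\nabla\cdot A_*\nabla$, and let $u$ solve $\cL u=0$ with trace $z_a$. Then $|u|\le1$. If $f$ is a test function and $v\in H^1_0(Q)$ solves $\cL v=f$, then $\int_Quf=\int_{\partial Q}z_a\,A_*\nabla v\cdot\nu\to0$. So $u\to0$ weakly. On $Q\cap\supp\nabla\chi_a$, the function $u$ is bounded in $C^2$ by interior and flat-boundary Schauder estimates \cite{GT}, hence tends to $0$ in $C^1$. Thus $y:=(1-\chi_a)u\in H^1_0(Q)$ satisfies $\|\cL y\|_\infty\to0$. By the maximum principle and Lemma \ref{lem:flux}, $\|\nabla y\|_\infty\to0$. The conormal derivative of $y$ is $(1-\chi_a)j_a$, which proves the claim.

By symmetry and \eqref{eq:affine}, $\int_{\partial Q}j_al=\int_{\partial Q}z_a\partial_\nu l=0$ for affine $l$. Hence the moments of $\chi_aj_a$ of order at most one tend to $0$. Subtracting a small combination of fixed bumps, we obtain a smooth $\zeta_a$ on the top face, supported in $B_a$ and orthogonal to affine functions, with $\|\zeta_a-j_a\|_\infty\to0$. Put
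\[
Z_a(x):=\big(z_a(x')+(x_n-1)\zeta_a(x')\big)\chi(x_n-1),
\]
where $\chi\in C_c^\infty(-\frac12,\frac12)$ equals $1$ near $0$. Then (c) holds for large $\lambda$. Property (a) follows from the disjoint supports and the vanishing moments. For (b), the faces other than the top one control $l$. The $z_a$ have disjoint supports and $L^2$ norms bounded below for large $\lambda$, so the top face then controls $s$.
\end{proof}

\paragraph{Restoring reciprocity through a face:}
The $z_a$ are linearly independent modulo affine functions on the disc $|x'|<\frac12$. Fix test functions $\psi_0,\dots,\psi_N$ on this disc such that
\[
\int\psi_0=1,\qquad \int\psi_az_b=\delta_{ab},\qquad \int\psi_al=0\qquad(a,b\ge1,\ l\text{ affine}).
\]
Suppose that, on the top face, a tuple has the form $W=\eta(z_1,\dots,z_m)+(\text{affine})+E$, with $\eta>0$. When $E=0$, the matrix $(\int\psi_aw_b)_{0\le a,b\le m}$ is triangular with diagonal $(1,\eta,\dots,\eta)$. So if $E$ is uniformly small, there are linear combinations $\tilde\psi_a$ of the $\psi_a$ with $\int\tilde\psi_aw_b=\delta_{ab}$. Their coefficients are bounded in terms of $\eta$ and of a bound for the affine part. Make the replacement
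\begin{equation}\label{eq:balance}
w_b\ \longmapsto\ w_b-(x_n-1)\chi(x_n-1)\sum_{0\le a<b}[w_a,w_b]_Q\,\tilde\psi_a(x').
\end{equation}
For $a<b$, this changes $[w_a,w_b]_Q$ by $-[w_a,w_b]_Q$, so the new tuple is reciprocal on $Q$. The traces on $\partial Q$ are unchanged, and the normal derivatives change only on the top face. The $C^2$ norm of the correction is at most a constant times the size of the brackets. We call this \emph{balancing} the cube through that face. It transfers the brackets to the cube on the other side. (Similar compatibility conditions are moved along a tree in \cite[Section 3.2]{CJLT2}.)

\subsection{One subdivision}

For an integer $1/r\ge4$, let $D:=(1-2r)Q$, and tile the closure of $Q\setminus D$ by translates of $rQ$. We call these the \emph{small cubes}. There are at most $2nr^{1-n}$ of them.

\begin{proposition}\label{prop:step}
There is $R_0=R_0(n,N)$, and for each $R\ge R_0$ there is $M_0$, such that the following holds for $M\ge M_0$ and all sufficiently small $r$. There is a finite family of smooth positive functions on $D$, equal to $1$ near $\partial D$, such that for each $W\in\cC(R,M)$ one can find $\sigma$ in the family and a tuple $\widehat W$ on $Q$ with:
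\begin{itemize}
\item[(i)] $\widehat W=W$ near $\partial Q$;
\item[(ii)] $\nabla\cdot(\sigma\nabla\widehat W)=0$ in $D$;
\item[(iii)] $\widehat W$ is $(R,M)$-admissible on every small cube.
\end{itemize}
\end{proposition}

\begin{proof}
The parameters are chosen in the order
\[
(\varepsilon_0,R_0),\quad R,\quad\eta,\quad M_0,\quad M,\quad r,\quad\tau.
\]
The numbers $\varepsilon_0$ and $R_0$ depend only on $n,N$ and are specified in Step 6. Fix the corresponding carriers, and write $Z=(Z_1,\dots,Z_m)$. Constants denoted $C_Z$ depend only on $n,N$ and the carriers. Constants in $O(\cdot)$ may also depend on $R,\eta,M$, and those in $O_r(\cdot)$ on $r$ as well. None depends on $W$.

\paragraph{Step 1. Adding carriers:}
For a small cube $q$, let $d(q)\in\{1,\dots,n\}$ be the number of its faces lying on $\partial Q$. Choose one of them, and call the opposite face the \emph{inlet} of $q$. Across the inlet lies $D$ if $d(q)=1$, and otherwise a small cube $q'$ with $d(q')=d(q)-1$.

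Let $F$ be a face of a small cube, not contained in $\partial Q$. If $F$ is the inlet of $q$, put $q_F:=q$ and $\eta_F:=\eta^{d(q)}$. If $F$ is not an inlet, let $q_F$ be either of the two small cubes containing it, and put $\eta_F:=\eta^{n+1}$. Let $T_F$ be a similarity taking $Q$ to $q_F$ and the top face to $F$. Define
\[
W^1:=W+r\sum_F\eta_F\,Z\circ T_F^{-1}.
\]
For a small cube $q$ with inlet $F$ and a tuple $V$ on $Q$, write
\[
V_q(x):=r^{-1}\big(V(T_Fx)-W(T_F0)\big),\qquad x\in Q.
\]
By Taylor's formula,
\begin{equation}\label{eq:blow}
W^1_q=B_qx+\eta^{d(q)}(Z+Y_q)+O(r)\quad\text{in }C^2(Q),\qquad \|Y_q\|_{C^2}\le C_Z\eta.
\end{equation}
Here $B_q=O(1)$ is a constant matrix, and $Y_q$ collects the carriers on the other faces of $q$.

\paragraph{Step 2. First balancing:}
Carriers on different faces have Cauchy data with disjoint supports. By Lemma \ref{lem:carriers}(a), the tuple $B_qx+\eta^{d(q)}(Z+Y_q)$ is therefore reciprocal. Hence the brackets of $W^1_q$ are $O(r)$.

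Balance each small cube through its inlet, in order of decreasing $d(q)$. A cube is not modified again once it has been balanced. There are $n$ rounds, and each cube receives at most $2n$ corrections. So the resulting tuple $W^2$ still satisfies \eqref{eq:blow}, and for small $r$,
\begin{equation}\label{eq:W2}
\|\nabla^j(W^2-W)\|_\infty\le C_Z\eta\,r^{1-j}\quad(j=0,1,2),\qquad \|\nabla^2W^2\|_\infty\le C_Z/r.
\end{equation}
The tuple $W^2$ is reciprocal on every small cube and equals $W$ near $\partial Q$. By additivity, it is reciprocal on $D$.

\paragraph{Step 3. A kernel for the inner cube:}
Let $(A,k)$ be the pair attached to $W$ by Definition \ref{def:adm}, and put $V(x):=W^2((1-2r)x)$. Write
\[
V-W=\big(W((1-2r)\,\cdot)-W\big)+(W^2-W)((1-2r)\,\cdot).
\]
The first term is $O(r)$ in $C^1$ and $O(1)$ in $C^2$, and we apply \eqref{eq:flux} to it with $\rho=\sqrt r$. To the second term we apply \eqref{eq:flux} with $\rho=r$, using \eqref{eq:W2}. The defect of $V$ with respect to $(A,k)$ is thus at most $C_Z\eta+O(\sqrt r)$.

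The tuple $V$ is reciprocal and, for small $r$, satisfies Definition \ref{def:adm}(ii) with $2R$ in place of $R$. Choose $\eta$ small in terms of $R$, and then $r$ small. Since $k\ge R^{-1}$, \eqref{eq:absorb} gives
\begin{equation}\label{eq:inner}
\partial_\nu V=\Lambda_AV+K_{k'}V\qquad\text{for a bounded symmetric kernel }k'\ge0.
\end{equation}

\paragraph{Step 4. Replacing the kernel by a conductivity:}
Now $r$ is fixed and $\tau\ll r$. Set $D^\pm:=(1-2r\pm\tau)Q$ and $\lambda:=(1-2r-\tau)/(1-2r)$. Let $\chi_0$ be a cutoff equal to $1$ on $(1-\frac32r)Q$ and supported in $(1-r)Q$. Put
\[
W^3:=W^2+\chi_0\big(W^2(\cdot/\lambda)-W^2\big).
\]
Then $\|W^3-W^2\|_{C^1}=O_r(\tau)$, and $\|\nabla^2W^3\|_\infty\le C_Z/r$ for small $\tau$. On $D^-$, the tuple $W^3$ is a dilate of $V$. It therefore satisfies \eqref{eq:inner} on $\partial D^-$ with the rescaled pair
\[
A(x/b),\qquad b^{-n}k'(x/b,y/b),\qquad b:=1-2r-\tau.
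\]
Let $\cE$ be the energy \eqref{eq:energy} of this pair, and let $U^0$ minimize it, componentwise, on $W^3+H^1_0(D^+)$.

Let $\widetilde W$ equal $W^3$ on the shell $D^+\setminus D^-$, and let it solve the equation with coefficient $A(x/b)$ in $D^-$, with the same trace. By \eqref{eq:inner}, the bilinear form of $\cE$ satisfies
\[
\cE(U^0-\widetilde W,\varphi)=\int_{D^+\setminus D^-}\varphi\,\Delta W^3,\qquad\varphi\in H^1_0(D^+).
\]
This form obeys the comparison principle, because $k'\ge0$ implies $\cE(v,v^-)\le-\cE(v^-)$ for $v^-:=\max(-v,0)$. Consider the $C^{1,1}$ function
\[
\tfrac12\|\Delta W^3\|_\infty\Big(4n\tau^2-\sum_i(|x_i|-b)_+^2\Big).
\]
It is nonnegative on $D^+$ and constant on $D^-$, and its Laplacian is at most $-\|\Delta W^3\|_\infty$ on the shell. Using it as a barrier gives $|U^0-W^3|\le C_Z\tau^2/r$ on the shell.

Lemma \ref{lem:approx} provides a smooth scalar $\sigma$, equal to $1$ outside $D^-$, whose solution $U\in W^3+H^1_0(D^+)$ is as close to $U^0$ in $L^2$ as we wish. Both are harmonic in the shell. We can therefore arrange that
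\begin{equation}\label{eq:mid}
|U-W^3|\le C_Z\tau^2/r\qquad\text{on }\{\dist(x,\partial D)\le\tau/2\}.
\end{equation}

Finitely many $\sigma$ suffice for this. Indeed, as $W$ ranges over $\cC(R,M)$, the tuples $W^3$ form a bounded subset of $C^2(D^+)$. Choose a finite $\tau^2$-net of this set in the uniform norm, and one $\sigma$ for each point of the net. By the maximum principle, \eqref{eq:mid} holds for every $W$, with the conductivity of a nearest net point and a larger $C_Z$.

If $\dist(x,\partial D)\le\tau/4$, subtract from $U$ the affine Taylor polynomial of $W^3$ at $x$, and apply interior estimates for harmonic functions. By \eqref{eq:mid},
\[
|\nabla^j(U-W^3)(x)|\le C_Z\tau^{2-j}/r,\qquad j=0,1,2.
\]
Take a cutoff $\chi_1$ equal to $1$ near $D$ and supported within distance $\tau/4$ of $D$, with $|\nabla^j\chi_1|\le C\tau^{-j}$. The smooth tuple $W^4:=W^3+\chi_1(U-W^3)$ satisfies (i) and (ii). On $Q\setminus D$,
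\[
\|W^4-W^2\|_{C^1}=O_r(\tau),\qquad\|\nabla^2W^4\|_\infty\le C_Z/r.
\]

\paragraph{Step 5. Second balancing:}
The brackets of $W^4$ on the small cubes are $O_r(\tau)$. They sum to zero, since $W^4$ is reciprocal on $Q$ by (i), and on $D$ by (ii) and Green's formula. The small cubes are connected through their common faces, and each such face has carriers. Choose a spanning tree and, starting from the leaves, balance each cube through the face shared with its parent. The root is then reciprocal as well.

The corrections are $O_r(\tau)$ in $C^2$ and vanish near $D$ and $\partial Q$. So the result $\widehat W$ satisfies (i) and (ii), and is reciprocal on each small cube. For $\tau$ small enough,
\begin{equation}\label{eq:final}
\widehat W_q=B_qx+\eta^{d(q)}(Z+Y_q+E_q),\qquad\|E_q\|_{C^1}=O(r),\qquad\|E_q\|_{C^2}\le C_Z\eta^{-n}.
\end{equation}

\paragraph{Step 6. Admissibility:}
Here $C_0$ denotes constants depending only on $n$ and $N$, and in particular not on $\varepsilon_0$. Let $w$ be a linear combination of $1$ and the components of $\widehat W_q$, with $\|w\|_{L^2(\partial Q)}=1$. By \eqref{eq:final},
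\[
w=s\cdot(Z+Y_q+E_q)+l,\qquad l\text{ affine}.
\]
For small $\eta$ and $r$, Lemma \ref{lem:carriers}(b) gives $|s|+\|l\|_{C^1}\le2/c_0$. It also shows that the traces of $1$ and of the components of $\widehat W_q$ are linearly independent. Consequently $|w|\le C_0$ on $\partial Q$, and $\|w\|_{C^2}\le C_Z\eta^{-n}$. By \eqref{eq:affine}, Lemma \ref{lem:carriers}(c) and \eqref{eq:flux}, the defect of $w$ with respect to $(A_*,k_*)$ is at most
\[
C_0\varepsilon_0+C_Z\eta+O(\sqrt r).
\]

Let $W^\circ$ be an $L^2(\partial Q)$-orthonormal basis of the linear combinations with zero mean on $\partial Q$. It is reciprocal and satisfies Definition \ref{def:adm}(ii) with constant $C_0$. By \eqref{eq:absorb}, it has zero defect with respect to some $(A_*,k'')$, where
\[
\|k''-k_*\|_\infty\le C_0\varepsilon_0+C_Z\eta+O(\sqrt r).
\]
Choose $\varepsilon_0$ with $C_0\varepsilon_0\le k_*/4$, and put $R_0:=\max(C_0,2/k_*)$. For small $\eta$ and $r$, we get $\frac12k_*\le k''\le\frac32k_*$. Thus $W^\circ\in\cC(R_0,M_0)$ with $M_0:=C_Z\eta^{-n}$. No condition imposed on $\eta$ involved $M$, so the order of the choices is legitimate, and (iii) follows.
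\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}

The classes $\cC(R,M)$ increase with $R$ and $M$, so we may assume $R\ge R_0$ and $M\ge M_0$. Take $r$ as in Proposition \ref{prop:step}, with $2nr^{1-\theta}\le\frac12$. After a similarity and an affine change of the tuple, the proposition applies to any $(R,M)$-admissible tuple on any cube. Apply it on $Q$, then on each small cube, and so on.

After $j$ generations we have a union $\mathcal D_j$ of inner cubes on which $\sigma$ is defined, a family $\mathcal Q_j$ of remaining cubes, and a smooth tuple $U_j$ on $Q$. This tuple equals $W$ near $\partial Q$, solves the equation on $\mathcal D_j$, and is $(R,M)$-admissible on each $q\in\mathcal Q_j$. Later generations do not change it on $\mathcal D_j$.

The family $\mathcal Q_j$ consists of at most $(2nr^{1-n})^j$ cubes of side $2r^j$. Hence $|Q\setminus\mathcal D_j|\to0$, and the sides of all the inner cubes satisfy $\sum_i\ell_i^{n-\theta}\le2^{n+1}$. Only finitely many profiles of $\sigma$ occur, which gives $\kappa$.

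By Green's formula, for smooth $\varphi$,
\begin{equation}\label{eq:stage}
\int_{\mathcal D_j}\sigma\nabla U_j\cdot\nabla\varphi+\sum_{q\in\mathcal Q_j}\int_{\partial q}\varphi\,\partial_\nu U_j=\int_{\partial Q}\varphi\,\partial_\nu W.
\end{equation}
If $W^\circ\in\cC(R,M)$ and $w=s\cdot W^\circ+\text{const}$, then Definition \ref{def:adm} gives
\[
\int_{\partial Q}w\,\partial_\nu w\ \ge\ \int_{\partial Q}wK_kw\ \ge\ R^{-2}|s|^2,\qquad\|\nabla w\|_\infty\le M|s|.
\]
By scaling, each component $w$ of $U_j$ satisfies
\[
|q|\,\|\nabla w\|^2_{L^\infty(q)}\le C\int_{\partial q}w\,\partial_\nu w,\qquad q\in\mathcal Q_j.
\]
Testing each component of \eqref{eq:stage} with itself, we find, uniformly in $j$,
\[
\int_{\mathcal D_j}|\nabla U_j|^2+\sum_{q\in\mathcal Q_j}|q|\,\|\nabla U_j\|^2_{L^\infty(q)}\le C.
\]
So $U_j$ converges weakly in $H^1$ to some $U\in W+H^1_0(Q)^m$, which equals $U_j$ on $\mathcal D_j$.

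Since $\int_{\partial q}\partial_\nu U_j=0$, we may subtract a constant from $\varphi$ in each term of the sum in \eqref{eq:stage}. That sum is then at most
\[
C\|\nabla\varphi\|_\infty\sum_{q\in\mathcal Q_j}|q|\,\|\nabla U_j\|_{L^\infty(q)}\le C\|\nabla\varphi\|_\infty|Q\setminus\mathcal D_j|^{1/2}\longrightarrow0.
\]
This proves \eqref{eq:realize} for smooth $\varphi$, and by density for all $\varphi\in H^1(Q)$. \qed

\section{Global questions}\label{sec:global}

\subsection{A resistor network on the shell}

\paragraph{Cells and stars:}
For $j\ge0$, tile the layer $\{1+2^{-j-1}\le|x|_\infty\le1+2^{-j}\}$ by cubes of side $2^{-j-1}$. We call these cubes \emph{cells}, and write $\ell_q$ for the side of a cell $q$. Two cells are \emph{adjacent} if their intersection has dimension $n-1$. This intersection, which is a face of the smaller cell, is called an \emph{interface}.

We use an indexed family of finite sets of cells, called \emph{stars}. There is one star $S_p$ for each cell $p$, formed by all the cells that meet $p$. There is one more star $S_\infty$, formed by the layer $j=0$. Each star is connected through adjacency. The number of cells in a star, and the number of stars containing a cell, are bounded in terms of $n$.

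Let $\phi_p\ge0$ be a rescaled copy of a fixed bump, equal to $1$ on $p$ and supported in the concentric cube of side $\frac98\ell_p$. Let $0\le\phi_\infty\le1$ be smooth, equal to $1$ near $\partial(2Q)$ and supported within distance $\frac1{16}$ of it. On $2Q\setminus Q$, put
\[
\rho_{S_\infty}:=\phi_\infty,\qquad\rho_{S_p}:=(1-\phi_\infty)\,\phi_p\Big/\sum_{p'}\phi_{p'}.
\]
This is a smooth partition of unity, and $\rho_S$ vanishes near every cell outside $S$. All the $\rho_S$ are constant on the \emph{central half} of each interface, that is, on the concentric $(n-1)$-cube with half its side.

\paragraph{The network:}
Choose a spanning tree of the adjacency graph of each star, and let $\varepsilon>0$. The network has three kinds of nodes:
\begin{itemize}
\item one \emph{center} in each cell;
\item a node $(S,p,q)$ in the cell $q$, for each star $S$ and each pair $p,q\in S$;
\item a \emph{port} for each star $S$, each $p\in S$ and each edge of the tree of $S$, located on the interface corresponding to that edge.
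\end{itemize}
The nodes of the last two kinds with given $(S,p)$ form the \emph{line} $(S,p)$. Join $(S,p,q)$ to each port of its line lying on $\partial q$ by the conductance $\ell_q^{n-2}$. Join it also to the center of $q$, by the conductance $\ell_q^{n-2}$ if $q=p$, and $\varepsilon\ell_q^{n-2}$ otherwise. Thus the line $(S,p)$ brings approximately the potential of the center of $p$ to every cell of $S$.

Given values $v=(v_e)$ at the ports on $\partial q$, extend them to the nodes inside $q$ by Kirchhoff's law. These inner nodes form a connected graph, to which each port is attached. By the discrete strong maximum principle, the potential $t_q(v)$ of the center is a convex combination of the $v_e$ with strictly positive weights. For the same reason, the current entering $q$ at the port $e$ is
\[
I^q_e(v)=\sum_{e'}c^q_{ee'}(v_e-v_{e'}),\qquad c^q_{ee'}=c^q_{e'e}>0,
\]
where we set $c^q_{ee}:=\ell_q^{n-2}$. Put $\cE_q(v):=\sum_ev_eI^q_e(v)$. For fixed $\varepsilon$, this is comparable to $\ell_q^{n-2}\max|v_e-v_{e'}|^2$, uniformly in $q$.

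A function $v$ on the set of all ports is \emph{harmonic} if $I^q_e(v)+I^{q'}_e(v)=0$ whenever the port $e$ lies between $q$ and $q'$. The purpose of the lines is to let all the cells of a star compute a common value, each from its own ports and with positive weights.

\begin{lemma}\label{lem:star}
For $\varepsilon$ small enough, depending only on $n$, the following holds. For each star $S$ and each $q\in S$, there is a probability vector $a^{q,S}$ on the ports of $q$, with strictly positive entries, such that
\[
a^{q,S}\cdot v=\frac1{\#S}\sum_{p\in S}t_p(v)\qquad\text{for every harmonic }v.
\]
\end{lemma}

\begin{proof}
For each $p\in S$, choose a port $e_p$ of the line $(S,p)$ on $\partial q$. This line is attached only to the centers of the cells of $S$. Solving Kirchhoff's equations on it gives $v_{e_p}=\sum_{p'\in S}P_{pp'}t_{p'}$ for a stochastic matrix $P$ independent of $v$. As $\varepsilon\to0$, $P$ tends to the identity. The convergence is uniform, since only finitely many lines occur up to relabelling and a common factor in the conductances.

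Inverting $P$, we obtain
\[
\frac1{\#S}\sum_{p\in S}t_p=\frac{t_q}{2\,\#S}+\sum_{p\in S}\alpha_pv_{e_p},
\]
where $\alpha_p\to(1-\frac12\delta_{pq})/\#S$, and the coefficients on the right sum to one. For small $\varepsilon$, all the $\alpha_p$ are positive. It remains to write $t_q$ as a strictly positive combination of the ports of $q$.
\end{proof}

We fix such an $\varepsilon$.

\subsection{The Cauchy data of a cell}

\paragraph{Potentials:}
Give each port $e$ its own closed disc $\Delta_e$ in the central half of its interface. These discs are rescaled copies of members of a fixed finite family of disjoint discs. For small $\vartheta>0$, let $G_e$ be the concentric disc whose radius is $1-\vartheta$ times that of $\Delta_e$. Choose $\beta_e\in C_c^\infty(\Omega)$, whose support meets the boundaries of the cells only within $\Delta_e$, such that
\begin{equation}\label{eq:beta}
0\le\beta_e\le1+C\vartheta,\qquad\beta_e=\text{const}\ge1\ \text{ on }G_e,\qquad\int_{\Delta_e}\beta_e^2=\int_{\Delta_e}\beta_e=:\mu_e.
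\end{equation}
To obtain it, take a cutoff $0\le\beta\le1$ equal to $1$ on $G_e$, and multiply it by $\int_{\Delta_e}\beta\big/\int_{\Delta_e}\beta^2$. For arbitrary values $v$ at the ports of $q$, define on $q$
\[
w_q^0(v):=\sum_e\beta_ev_e+\Big(1-\sum_e\beta_e\Big)a^q(x)\cdot v,\qquad a^q(x):=\sum_{S\ni q}\rho_S(x)\,a^{q,S}.
\]

\paragraph{Fluxes:}
For an interface $F$, let $V_F$ be the finite-dimensional span of the traces on $F$ of all the $\rho_S$ and $\beta_e$. It contains the trace of $w^0_q(v)$, since the $\rho_S$ are constant on each disc. Using test functions dual to a basis of $V_F$, fix a linear map $\Pi_F$ from $C^\infty(F)$ to the test functions on the interior of $F$, such that $f-\Pi_Ff$ is orthogonal to $V_F$ in $L^2(F)$ for all $f$.

Let $\delta>0$. Define $w_q(v)$ as a smooth function on $q$, linear in $v$, with the same trace as $w^0_q(v)$, and such that on each interface $F\subset\partial q$,
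\begin{equation}\label{eq:cellflux}
\partial_\nu w_q(v)=\delta^{-1}J(v)+(1-\Pi_F)\,\partial_\nu w^0_q(v),\qquad J(v):=\sum_e\frac{\beta_e}{\mu_e}I^q_e(v).
\end{equation}
The required change of normal derivative is compactly supported in the interiors of the interfaces. We produce it by terms of the form used in \eqref{eq:balance}. Near $\partial(2Q)$, the function $w_q(v)$ remains equal to the constant $a^{q,S_\infty}\cdot v$. If $v\equiv1$, then $w_q(v)\equiv1$.

The last term in \eqref{eq:cellflux} is orthogonal to the traces, and $\int\beta_e(1-\beta_e)=0$ by \eqref{eq:beta}. Therefore
\begin{equation}\label{eq:pairing}
\int_{\partial q}w_q(v)\,\partial_\nu w_q(v')=\delta^{-1}\sum_ev_eI^q_e(v'),
\end{equation}
which is symmetric in $v$ and $v'$.

Let $W_q$ be the tuple of the functions $w_q(v)$, where $v$ ranges over the indicator functions of all but one of the ports of $q$. By \eqref{eq:pairing}, it is reciprocal. Up to translation and dilation, only finitely many arrangements of cells, trees and discs occur around a cell. We let the vectors $a^{q,S}$, the cutoffs and the maps $\Pi_F$ depend only on the arrangement. Then only finitely many tuples $W_q$ occur, up to translation and dilation.

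\begin{lemma}\label{lem:cell}
If $\vartheta$, and then $\delta$, are small enough, there are $N,R,M$ such that $W_q$ is $(R,M)$-admissible for every cell $q$.
\end{lemma}

\begin{proof}
It suffices to treat one cell. Rescale it to $Q$, multiplying the conductances by $(\ell_q/2)^{2-n}$, which preserves \eqref{eq:cellflux}. Drop the index $q$, let $|v_e|\le1$, and write $w=w(v)$ and $J=J(v)$. The constants $C$ below do not depend on $\vartheta$ or $\delta$. All the numbers $c_{ee'}$, $a_e(x)$, $\mu_e$ and $|G_e|$ lie in $[C^{-1},C]$.

Put $c_e:=\sum_{e'}c_{ee'}$ and $G:=\bigcup_eG_e$. Let $\lambda(x):=c_e/\mu_e$ on $\Delta_e$, and $\lambda(x):=\vartheta$ on the rest of $\partial Q$. Define
\[
\pi_{e'}(x):=\begin{cases}\lambda(x)\big[(1-\beta_e(x))\,a_{e'}(x)+\beta_e(x)\,c_{ee'}/c_e\big]&\text{on }\Delta_e,\\ \lambda(x)\,a_{e'}(x)&\text{off the discs.}\end{cases}
\]
For small $\vartheta$, we have $C^{-1}\lambda\le\pi_{e'}\le C\lambda$. Since $\sum_{e'}\pi_{e'}=\lambda$, the formula for the trace of $w$ gives the exact identity
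\begin{equation}\label{eq:drift}
\sum_{e'}\pi_{e'}(x)\big(w(x)-v_{e'}\big)=J(x),\qquad x\in\partial Q.
\end{equation}
Define a symmetric kernel by
\[
k_0(x,y)=k_0(y,x):=\begin{cases}c_{ee'}/(|G_e||G_{e'}|)&x\in G_e,\ y\in G_{e'},\\ \pi_{e'}(x)/|G_{e'}|&x\notin G,\ y\in G_{e'},\\ \delta&x,y\notin G.\end{cases}
\]
It satisfies
\begin{equation}\label{eq:k0}
k_0(x,y)\ge C^{-1}\big(\lambda(x)1_G(y)+1_G(x)\lambda(y)\big).
\end{equation}

On $G_e$, the function $w$ is a constant within $C\vartheta$ of $v_e$. For $x\notin G$, \eqref{eq:drift} therefore gives
\[
|K_{k_0}w(x)-J(x)|\le C\vartheta\lambda(x)+C\delta.
\]
For $x\in G_e$, both $K_{k_0}w(x)$ and $J(x)$ are within $C\vartheta$ of $I_e(v)/|G_e|$, because $\int_{\partial Q\setminus G}\lambda\le C\vartheta$. Moreover, $\Lambda_{\Imm}w$ and the last term of \eqref{eq:cellflux} do not depend on $\delta$, and they are bounded, the former by \eqref{eq:flux}. Hence, if $\delta$ is small in terms of $\vartheta$,
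\[
\Phi:=\delta\,\partial_\nu W-\delta\Lambda_{\Imm}W-K_{k_0}W\qquad\text{satisfies}\qquad|\Phi|\le C\vartheta\lambda.
\]

The map $v\mapsto(w|_{G_e})_e$ is close to the identity. So there are functions dual to $1$ and the components of $W$ which are supported in $G$ and bounded by $C$. Apply Lemma \ref{lem:kernel} with these functions, as we may since $W$ is reciprocal. It gives a symmetric $\hat k$ with $K_{\hat k}W=\Phi$ and
\[
|\hat k(x,y)|\le C\vartheta\big(\lambda(x)1_G(y)+1_G(x)\lambda(y)\big).
\]
By \eqref{eq:k0}, $|\hat k|\le k_0/2$ for small $\vartheta$. Thus $W$ has zero defect with respect to $(\Imm,\delta^{-1}(k_0+\hat k))$, and this kernel lies between two positive constants. Finally, $W$ is smooth, and the traces of $1$ and of its components are linearly independent. So all the conditions of Definition \ref{def:adm} hold for some $R$ and $M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shield}}

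\paragraph{Step 1. The conductivity:}
On each cell $q$, let $\sigma$ be the conductivity realizing $W_q$ given by Lemma \ref{lem:cell} and Theorem \ref{thm:exact}. By linearity, it realizes $w_q(v)$ for every $v$. Put $\sigma=1$ wherever it has not been defined. The bound $\kappa$ does not depend on the cell.

Up to a null set, $\Omega$ is tiled by cubes of sides $\ell_i$ on which $\sigma$ has one of finitely many smooth profiles. Hence $\sigma$ is smooth outside a compact null set. Moreover $\sum_i\ell_i^{n-\theta}\le C\sum_q\ell_q^{n-\theta}<\infty$, since the layer $j$ has at most $C2^{j(n-1)}$ cells. Thus
\[
\|\sigma(\cdot+y)-\sigma\|_{L^1}\le C\sum_i\ell_i^{n-1}\min(\ell_i,|y|)\le C|y|^\theta.
\]
As $\sigma-1$ is bounded and compactly supported, this gives $\sigma-1\in W^{s,p}$ for $sp<\theta$.

\paragraph{Step 2. A network solution with a given trace:}
Let $u$ be as in the theorem. We use the following standard fact, proved by cutting off near $\partial Q$:
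\begin{equation}\label{eq:trace}
f\in H^1(\Omega),\quad\sum_q\ell_q^{-2}\|f\|^2_{L^2(q)}<\infty\quad\Longrightarrow\quad f|_{\partial Q}=0.
\end{equation}
For each star $S$, pick a port $e(S)$ on one of its lines. For a function $v$ on all the ports, put
\[
\tilde v:=\sum_S\rho_S\,v_{e(S)},\qquad\cE(v):=\sum_q\cE_q(v).
\]
Consecutive cells in the tree of a star share a port. So the squared oscillation of $v$ over the ports of the cells of $S$ is at most $C\sum_{q\in S}\ell_q^{2-n}\cE_q(v)$. It follows that $\|\nabla\tilde v\|^2_{L^2(\Omega)}\le C\cE(v)$.

Let $v^0_e$ be the mean of $u$ over one of the two cells containing $e$. Poincar\'e's inequality on unions of adjacent cells gives
\[
\cE(v^0)+\sum_q\ell_q^{-2}\|u-\tilde v^0\|^2_{L^2(q)}\le C\|\nabla u\|^2_{L^2(\Omega)}.
\]
By \eqref{eq:trace}, $\tilde v^0=u$ on $\partial Q$.

Now minimize $\cE(v)$ among all $v$ of finite energy with $\tilde v=u$ on $\partial Q$. Along a minimizing sequence, $\tilde v$ is bounded in $H^1(\Omega)$. Its value $v_{e(S_\infty)}$ near $\partial(2Q)$ is therefore bounded, and by connectedness so is each $v_e$. A subsequence converges at every port, and the corresponding $\tilde v$ converge weakly in $H^1(\Omega)$. By Fatou's lemma, the limit $v$ is a minimizer. Changing one port value does not affect the trace on $\partial Q$, so $v$ is harmonic.

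\paragraph{Step 3. Gluing:}
On each cell, let $U$ be the solution of $\nabla\cdot(\sigma\nabla U)=0$ with the Cauchy data of $w_q(v)$. Let $F$ be the interface between $q$ and $q'$. Any star $S$ whose $\rho_S$ does not vanish near $F$ contains both cells. By Lemma \ref{lem:star}, $w^0_q(v)$ and $w^0_{q'}(v)$ are thus restrictions of the same smooth function near $F$. Since $v$ is harmonic, \eqref{eq:cellflux} then shows that the traces of $U$ agree on $F$ and that the outward fluxes are opposite. On $\partial(2Q)$, the flux vanishes and $U$ equals the constant
\[
c:=\frac1{\#S_\infty}\sum_{p\in S_\infty}t_p(v).
\]

By \eqref{eq:pairing}, $\int_\Omega\sigma|\nabla U|^2=\delta^{-1}\cE(v)$, so $U\in H^1(\Omega)$. By the maximum principle, $|U-\tilde v|$ on $q$ is at most $C$ times the oscillation of $v$ over the ports of the cells in the stars containing $q$. Hence \eqref{eq:trace} applies to $U-\tilde v$, and $U=u$ on $\partial Q$. Summing \eqref{eq:realize} over the cells gives
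\begin{equation}\label{eq:glued}
\int_\Omega\sigma\nabla U\cdot\nabla\varphi=0
\end{equation}
for all $\varphi\in H^1(\Omega)$ vanishing near $\partial Q$. By density, this holds whenever $\varphi$ has zero trace on $\partial Q$. No condition is imposed on $\partial(2Q)$.

\paragraph{Completion of the argument:}
Consider the function equal to $u-c$ on $Q$, to $U-c$ on $\Omega$, and to $0$ elsewhere. It belongs to $H^1$ and has compact support in $X$. Test the equation for $u$ with it, and use \eqref{eq:glued} with $\varphi=u-U$:
\[
0=\int_Q\gamma\nabla u\cdot\nabla u+\int_\Omega\sigma\nabla u\cdot\nabla U=\int_Q\gamma\nabla u\cdot\nabla u+\int_\Omega\sigma|\nabla U|^2.
\]
Hence $\nabla u=0$ on $Q$. \qed

\subsection{Proof of Theorem \ref{thm:unique}}

As in \cite{MB}, we use the Runge approximation together with linear and quadratic local solutions. Since no regularity is available, we work at Lebesgue points.

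\paragraph{Step 1. Runge approximation:}
We recall the duality argument of \cite{Lax}. Let $B\subset X$ be a closed ball, and let $f\in H^1(B)^*$ annihilate the restrictions of all the $u_g$. Let $v\in H^1_0(X)$ satisfy $\int_X\gamma\nabla v\cdot\nabla\varphi=f(\varphi|_B)$ for $\varphi\in H^1_0(X)$. Both sides vanish for $\varphi=u_g$, so this holds for all $\varphi\in H^1(X)$. By unique continuation, $v\in H^1_0(B)$. Hence $f$ annihilates every solution in $H^1(B)$. Every such solution is therefore a limit in $H^1(B)$ of functions $u_g$.

\paragraph{Step 2. The tensors are proportional:}
Take a dense sequence $(g_i)$ in $H^{1/2}(\partial X)$, with solutions $u_i$ for $\gamma$ and $u_i'$ for $\gamma'$. By polarization, $\nabla u_i\cdot\gamma\nabla u_j=\nabla u'_i\cdot\gamma'\nabla u'_j$ almost everywhere. So for almost every $x$ there is a unique linear map $T(x)$ which sends each $\nabla u_i(x)$ to $\nabla u_i'(x)$ and vanishes on the orthogonal complement of their span. The field $T$ is measurable and bounded. By Step 1, every $\gamma$-solution $w\in H^1(B)$ satisfies, in $B$,
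\begin{equation}\label{eq:T}
T\nabla w\text{ is a gradient},\qquad\nabla\cdot(\gamma'T\nabla w)=0,\qquad T\nabla w\cdot\gamma'T\nabla w=\nabla w\cdot\gamma\nabla w.
\end{equation}

Let $x_0$ be a Lebesgue point of $\gamma,\gamma',T$, with values $\gamma_0,\gamma_0',T_0$. Let $P$ be a polynomial with $\nabla\cdot(\gamma_0\nabla P)=0$. Let $w_r$ solve the equation with coefficient $\gamma(x_0+rx)$ in the unit ball, with trace $P$. The energy estimate gives $\nabla w_r\to\nabla P$ in $L^2$ as $r\to0$, so we may pass to the limit in the rescaled form of \eqref{eq:T}. Linear $P$ give $T_0^T\gamma_0'T_0=\gamma_0$. Quadratic $P$ show that $T_0H$ is symmetric for every symmetric $H$ with $\operatorname{tr}(\gamma_0H)=0$.

Put $\widehat T:=\gamma_0^{1/2}T_0\gamma_0^{-1/2}$. Then $\widehat TH$ is symmetric for every traceless symmetric $H$. Given orthonormal vectors $e_1,e_2,e_3$, the choices $H=e_i\otimes e_i-e_j\otimes e_j$ show that the bivector $\widehat Te_i\wedge e_i$ does not depend on $i$. Its exterior product with each of $e_1,e_2,e_3$ vanishes, so it is zero. Every vector is thus an eigenvector of $\widehat T$.

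It follows that $T=\mu^{-1}\Imm$ and $\gamma'=\mu^2\gamma$, for a scalar function $\mu$ with $\mu,\mu^{-1}\in L^\infty(X)$. By \eqref{eq:T}, $\mu\gamma\nabla w$ is divergence free for every local $\gamma$-solution $w$.

\paragraph{Step 3. The factor is constant:}
Define a bounded operator $\cR$ on $H^1_0(X)$ by
\begin{equation}\label{eq:R}
\int_X\gamma\nabla(\cR\varphi)\cdot\nabla w=\int_X\mu\gamma\nabla\varphi\cdot\nabla w\qquad\text{for all }w\in H^1_0(X).
\end{equation}
Let $\varphi$ and $f$ be test functions with disjoint supports, and let $w\in H^1_0(X)$ solve $-\nabla\cdot(\gamma\nabla w)=f$. The right-hand side of \eqref{eq:R} vanishes by Step 2, so $\int f\,\cR\varphi=0$. Thus $\supp\cR\varphi\subset\supp\varphi$. We can therefore define $\mu_0\in H^1_{\rm loc}(X)$ by setting $\mu_0=\cR\chi$ on any open set where the test function $\chi$ equals $1$.

Let $\chi_r$ be a standard cutoff, equal to $1$ on $B_r(x_0)$ and supported in $B_{2r}(x_0)$. The function $\cR\big(\chi_r(\varphi-\varphi(x_0))\big)$ is supported in $B_{2r}(x_0)$ and has $H^1$ norm $O(r^{n/2})$. Its $L^2$ norm is thus $O(r^{1+n/2})$. On $B_r(x_0)$ it equals $\cR\varphi-\varphi(x_0)\mu_0$. Lebesgue differentiation gives $\cR\varphi=\mu_0\varphi$, and \eqref{eq:R} becomes
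\[
\int_X\gamma\big((\mu_0-\mu)\nabla\varphi+\varphi\nabla\mu_0\big)\cdot\nabla w=0.
\]
Take $\varphi=w=t\chi\sin(x_1/t)$ and let $t\to0$. We get $\int(\mu_0-\mu)\gamma^{11}\chi^2=0$ for every test function $\chi$, so $\mu_0=\mu$. Now take $\varphi\ge0$ and $w=\mu_0$ near $\supp\varphi$. This gives $\nabla\mu_0=0$, so $\mu$ is constant.

Finally, $u_i'-\mu^{-1}u_i$ is constant in $X$, and its trace is $(1-\mu^{-1})g_i$. Choosing a nonconstant $g_i$ gives $\mu=1$, and hence $\gamma'=\gamma$. \qed

\appendix

\section{Auxiliary lemmas}

\subsection{Symmetric corrections}

The following is the usual formula for a symmetric operator with prescribed values on a subspace. Its matrix form is also used in \cite{OpenAI}.

\begin{lemma}\label{lem:kernel}
Let $w_a,\xi_a,\Phi_a\in L^\infty(\partial Q)$ for $0\le a\le m$, with $w_0=1$, $\Phi_0=0$ and $\int\xi_aw_b=\delta_{ab}$. Suppose that $\Gamma_{ab}:=\int\Phi_aw_b$ is symmetric. Then the symmetric kernel
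\[
\hat k(x,y):=\sum_{a,b}\Gamma_{ab}\,\xi_a(x)\xi_b(y)-\sum_a\big(\Phi_a(x)\xi_a(y)+\xi_a(x)\Phi_a(y)\big)
\]
satisfies $K_{\hat k}w_a=\Phi_a$ for all $a$.
\end{lemma}

\begin{proof}
Direct computation gives $\int\hat k(x,y)w_a(y)\,dy=-\Phi_a(x)$. For $a=0$, this reads $\int\hat k(x,y)\,dy=0$. The claim follows.
\end{proof}

The symmetry hypothesis holds when $\Phi$ is the defect of a reciprocal tuple. Under Definition \ref{def:adm}(ii), we may take for $\xi_a$ the dual basis in the span of the $w_a$, which is bounded by $C(n,N,R)$. Then $k':=k+\hat k$ gives \eqref{eq:absorb}.

\subsection{A gradient bound on the cube}

\begin{lemma}\label{lem:flux}
Let $A\in\{\Imm,A_*\}$ and $\cL:=\nabla\cdot A\nabla=A^{ij}\partial_i\partial_j$. If $y\in H^1_0(Q)$ and $\cL y\in L^\infty(Q)$, then
\[
\|\nabla y\|_\infty\le C(n)\big(\rho^{-1}\|y\|_\infty+\rho\|\cL y\|_\infty\big),\qquad0<\rho\le1.
\]
Moreover, \eqref{eq:flux} holds for all $f\in C^2(Q)$.
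\end{lemma}

\begin{proof}
Let $E:=\rho^{-1}\|y\|_\infty+\rho\|\cL y\|_\infty$, and let $d$ be the distance to one face. Since $A\ge\frac12\Imm$, the function $\rho^{-1}\|y\|_\infty d+\|\cL y\|_\infty d(\rho-d)$ is a barrier for $\pm y$ on $Q\cap\{d<\rho\}$. Hence $|y|\le Ed$ there, and this is obvious for $d\ge\rho$. So $|y|\le E\dist(\cdot,\partial Q)$. The interior gradient estimate on the ball with center $x$ and radius $\min(\rho,\dist(x,\partial Q))$ then gives $|\nabla y(x)|\le CE$.

Now let $u$ solve $\cL u=0$ with trace $f$, and apply this to $y:=u-f$. We have $\|y\|_\infty\le2\|f\|_\infty$ and $\|\cL y\|_\infty\le C\|\nabla^2f\|_\infty$. Together with the interpolation inequality for $\nabla f$, this bounds $\|\nabla u\|_\infty$ by the right-hand side of \eqref{eq:flux}. The normal trace of the divergence-free field $A\nabla u$ obeys the same bound.
\end{proof}

\end{document}
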